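\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{On the convergence to ground states in the nonlinear Schr\"odinger equation with potential, including arbitrarily low powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
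We study the nonlinear Schr\"odinger equation in dimension $N\ge3$ with a potential that has one bound state. For defocusing, energy subcritical nonlinearities we prove that every $H^1$ solution of small mass converges to a single ground state, however low the power and however large the energy. For nonlinearities of arbitrary sign which vanish like $|u|^{1+\alpha}$, and $N\ge4$, we prove convergence, scattering and decay at the free rate for small data of finite variance whenever $\alpha\ge4/(N+2)$. This range is optimal. Earlier results in these dimensions required $\alpha$ to exceed the Strauss exponent. The proofs combine virial and interaction Morawetz inequalities with Strichartz estimates.
\end{abstract}

\section{Introduction}
This paper concerns the large time dynamics of the nonlinear Schr\"odinger equation (NLS) with a potential,
\begin{align}
i\partial_tu&=(-\Delta+V(x))u+g(u),\qquad t\in\R,\quad x\in\R^N,\quad N\ge3,\label{u}\\
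u(0,x)&=u_0(x).\label{ic}
\end{align}
On the real line $g$ is real valued, odd and $C^1$, with
\begin{equation}\label{gest}
|g'(s)|\le C(|s|^{\alpha_1}+|s|^{\alpha_2}),\qquad 0<\alpha_1\le\alpha_2<\frac4{N-2}.
\end{equation}
On $\C$ it is defined by $g(e^{i\theta}s)=e^{i\theta}g(s)$. These assumptions hold throughout. The model cases are $g(u)=|u|^\alpha u$ (defocusing) and $g(u)=-|u|^\alpha u$ (focusing).

The operator $-\Delta+V$ will have one eigenvalue. A family of small periodic solutions, the ground states, bifurcates from it and forms the center manifold. We ask for which exponents this manifold attracts all small solutions. Kirr and M\i zrak \cite{km45} proved attraction, with decay rates, for $N=4,5$, for data small in $H^1\cap L^{(2+\alpha_2)/(1+\alpha_2)}$, and for $\alpha_1$ above the Strauss exponent
\begin{equation}\label{strauss}
\alpha_0(N)=\frac{2-N+\sqrt{N^2+12N+4}}{2N}.
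\end{equation}
They proved convergence to one particular ground state for $\alpha_1>4/N$ and more integrable data. Our results, stated precisely in Section \ref{se:main}, are the following.
\begin{enumerate}
\item If $g$ is defocusing, then \emph{every} $\alpha_1>0$ is allowed. The data need no localization, and only their $L^2$ norm has to be small. The solution converges to a single ground state in $L^p(\R^N)$, $2<p<2N/(N-2)$ (Theorem \ref{th:def}).
\item If $g$ has arbitrary sign, $N\ge4$, and $u_0,\nabla u_0,xu_0$ are small in $L^2$, then $\alpha_1\ge4/(N+2)$ suffices. This exponent is below $\alpha_0(N)$. The solution is asymptotically a periodic solution plus a free wave, and the radiation decays at the free rate for all $2\le p\le2N/(N-2)$ (Theorem \ref{th:sig}).
\item For the data of \cite{km45}, their estimates hold in every dimension $N\ge3$ under \eqref{gest} alone. Moreover the solution converges to a single ground state in the whole range $\alpha_1>\alpha_0(N)$ (Theorem \ref{th:lp}).
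\item The exponents $4/(N+2)$ and $\alpha_0(N)$ cannot be lowered, and the sign condition in the first result cannot be removed (Proposition \ref{pr:sharp}).
\end{enumerate}

The subject began with Soffer and Weinstein \cite{sw} and Pillet and Wayne \cite{pw}. Gustafson, Nakanishi and Tsai \cite{gnt} treated small $H^1$ data for $N=3$ and $\alpha_1\ge4/3$. Nakanishi \cite{na}, and Masaki, Murphy and Segata \cite{mms}, treated small mass and large energy for the cubic equation in $\R^3$. Powers between the Strauss exponent and $4/N$ were reached in \cite{kz,km3,km45} for $2\le N\le5$. On the line, Cuccagna and Maeda \cite{cm} proved local in space convergence of small $H^1$ solutions for all powers and both signs, and they posed the case of low powers in higher dimensions as an open problem. For pure powers and $N\ge3$, items 1 and 4 answer it: the statement is true in the defocusing case and can fail in the focusing case.

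For low powers and $H^1$ data the nonlinearity is not a perturbation of the linear flow, so we use its sign far from the origin. As in \cite{cm}, which builds on Kowalczyk, Martel and Mu\~noz \cite{kmm}, a virial inequality at a large scale is coupled to a linear estimate near the origin. Here the coupling is made by a logarithmic cutoff, whose commutator with $\Delta$ is small in the endpoint Strichartz norm. The part of the nonlinearity where the solution is large is estimated in $L^1_tL^1_x$, which makes the argument independent of the energy. Decay on all of $\R^N$ then follows from the interaction Morawetz inequality of \cite{ckstt}, which Visciglia \cite{vi} used for this purpose when $V=0$.

For $V=0$ the exponent $4/(N+2)$ is due to Cazenave and Weissler \cite{cw}, and the endpoint to Nakanishi and Ozawa \cite{no}. The underlying tool is the operator $x+2it\nabla$. It commutes neither with $V$ nor with the ground state, and the errors grow like $t$. We control them by a time weighted local decay estimate, proved in Section \ref{se:lin}, which is borderline for $N=4$.

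Some questions remain open. We do not reach $N=3$ in item 2 or $\alpha_1=\alpha_0(N)$ in item 3. Below $4/(N+2)$ we prove no scattering in the defocusing case, and we do not treat focusing equations with more strongly localized data.

\bigskip
\noindent{\bf Notations:} $H=-\Delta+V$, $\la x\ra=(1+|x|^2)^{1/2}$ and $\la f,h\ra=\int\bar fh\,dx$;

$\|\cdot\|_p$ is the norm of $L^p(\R^N)$, $p'$ is the conjugate exponent, $2^*=\frac{2N}{N-2}$ and $2_*=\frac{2N}{N+2}$;

$\|f\|_{H^k_s}=\|\la x\ra^sf\|_{H^k}$, $L^2_s=H^0_s$ and $\Sigma=H^1\cap L^2_1$;

$L^qX$ stands for $L^q((0,\infty),X)$, unless another time interval is specified;

$\sigma=\frac N2+2$ and $\beta=\min\{\alpha_1,\frac2N\}$ are fixed throughout.

\section{The Center Manifold}\label{se:cm}
The function $e^{-iEt}\psi(x)$ solves \eqref{u} exactly when
\begin{equation}\label{ev}
H\psi+g(\psi)=E\psi .
\end{equation}
Our hypothesis on the potential is the following.

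\medskip
\noindent{\bf (H1)}
\begin{itemize}
\item[(i)] $V$ is real valued and $|V(x)|\le C\la x\ra^{-N-4}$.
\item[(ii)] $H$ has exactly one eigenvalue $E_0$, and $E_0<0$. We denote by $\psi_0>0$ the normalized eigenfunction and by $P_c$ the orthogonal projection onto $\{\psi_0\}^\perp$.
\item[(iii)] $U(t)=e^{-iHt}P_c$ satisfies $\|U(t)\|_{L^1\to L^\infty}\le C|t|^{-N/2}$.
\end{itemize}
By \cite{jss}, (iii) holds if $\la x\ra^\rho V$ is a bounded operator on $H^\eta$ for some $\rho>N+4$ and $\eta>0$, $\hat V\in L^1$, and zero is neither an eigenvalue nor a resonance of $H$. Thus (H1) covers the potentials of \cite{km45}.

Fix $0<\gamma<\sqrt{-E_0}$. Let $Z$ be the space with norm $\|e^{\gamma|x|}f\|_\infty$, and let $Z^1=\{f:\ f,\nabla f\in Z\}$. The next result is a version of the usual bifurcation theorem \cite{pw,gnt,km45}, with the pointwise bounds that we need.

\begin{proposition}\label{pr:cm}
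Assume (H1). There are $\delta>0$, a continuous function $E:[0,\delta]\to(-\infty,E_0/2)$ which is $C^1$ on $(0,\delta]$, and a $C^1$ map $\Psi:\{a\in\C:|a|\le\delta\}\to Z^1$, continuous into $H^2$, such that $\Psi(a)$ solves \eqref{ev} with $E=E(|a|)$ and
$$\la\psi_0,\Psi(a)\ra=a,\qquad\Psi(e^{i\theta}a)=e^{i\theta}\Psi(a),\qquad|\nabla_x\Psi(a)|\le C|\Psi(a)|.$$
Moreover $\|\Psi(a)\|_2$ is a strictly increasing function of $|a|$.
\end{proposition}

\noindent\textbf{Proof:} Let $R_0=(-\Delta-E_0)^{-1}$. Its convolution kernel and the gradient of that kernel are integrable against $e^{\gamma'|x|}$ for all $\gamma'<\sqrt{-E_0}$. Hence $R_0$ maps $Z$ to $Z^1$, and $R_0V$ is compact on $Z$. By the standard exponential decay of eigenfunctions, $\psi_0=-R_0V\psi_0$ lies in $Z^1$. It spans the kernel of $1+R_0V$, whose range is annihilated by $V\psi_0$. Since $\la V\psi_0,R_0f\ra=-\la\psi_0,f\ra$, the Fredholm alternative shows that $R=(H-E_0)^{-1}P_c$ is bounded from $Z$ to $Z^1$.

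For $a>0$ we seek $\Psi=a(\psi_0+k)$ and $E=E_0+\mu$, with $k$ real and orthogonal to $\psi_0$. With $g_a(k)=a^{-1}g(a(\psi_0+k))$, equation \eqref{ev} reads
$$\mu=\la\psi_0,g_a(k)\ra,\qquad k=R[\mu k-g_a(k)].$$
On the unit ball of $Z$ the map $(a,k)\mapsto g_a(k)\in Z$ is $C^1$. By \eqref{gest}, $g_a$, $D_kg_a$ and $a\partial_ag_a$ are all $O(a^{\alpha_1})$. For small $a$ the contraction principle gives a $C^1$ solution with
$$\|k\|_{Z^1}+a\|\partial_ak\|_{Z^1}+|\mu|\le Ca^{\alpha_1}.$$
Therefore $\Psi(a)=a(\psi_0+k(|a|))$ is $C^1$ on a complex disc, and $\|\Psi\|_2^2=|a|^2(1+\|k\|_2^2)$ is increasing in $|a|$. Continuity in $H^2$ follows from \eqref{ev}.

For small $a>0$, the operator $H+g(\Psi)/\Psi$ is a small bounded perturbation of $H$. It has only one spectral point below $E_0/2$, so $\Psi$ is its lowest eigenfunction and $\Psi>0$. Also $|\Delta\Psi|\le C\Psi$. The interior gradient estimate and Harnack's inequality \cite[Chapter 8]{gt} give $|\nabla\Psi(x)|\le C\sup_{|y-x|<1}\Psi(y)\le C\Psi(x)$. $\Box$

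\medskip
The center manifold is $\cM=\{\Psi(a):|a|\le\delta\}$. Note that it contains zero. Two further hypotheses will be used, each in one theorem only. Put
$$G(s)=\int_0^sg(\tau)\,d\tau,\qquad K(s)=sg(s)-2G(s).$$

\noindent{\bf (H2)} $K(s)\ge0$ for $s>0$, and $s^{1+\alpha_2}\le C(s^{2+4/N}+K(s))$ for $s\ge1$.

\medskip
\noindent{\bf (H3)} $g\in C^2(0,\infty)$, $|g''(s)|\le C(s^{\alpha_1-1}+s^{\alpha_2-1})$ for $s>0$, and $|\nabla V(x)|\le C\la x\ra^{-N-4}$.

\begin{remark}
The inequality $K\ge0$ is the defocusing condition of Lin and Strauss \cite{ls}. It says that $G(s)/s^2$ is nondecreasing, so it implies $G\ge0$. The second inequality in (H2) is automatic if $\alpha_2\le1+4/N$, hence always if $N\ge4$. In every dimension (H2) holds for a finite sum of defocusing powers, with $\alpha_2$ the largest exponent. The condition on $g''$ in (H3) is the one in \cite{km45}.
\end{remark}

\section{Main Results}\label{se:main}
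If $\|u_0\|_2\le\delta$, conservation of mass allows us to decompose the solution as in \cite{km45}:
\begin{equation}\label{dc}
u(t)=\Psi(a(t))+r(t),\qquad a(t)=\la\psi_0,u(t)\ra,\qquad\la\psi_0,r(t)\ra=0 .
\end{equation}
We say that $u$ \emph{converges to a ground state} if there are $a_\pm\in[0,\delta]$ and a real function $\theta$, with $\theta(t)\to0$ as $|t|\to\infty$, such that
$$\lim_{t\to\pm\infty}\Big(\big\|\Psi(a(t))-e^{-it(E(a_\pm)+\theta(t))}\Psi(a_\pm)\big\|_{H^2\cap Z^1}+\|r(t)\|_p\Big)=0\quad\text{for all }2<p<2^* .$$

\begin{theorem}\label{th:def}
Let $N\ge3$ and assume (H1) and (H2). There is $\eps_0>0$ such that, for every $u_0\in H^1$ with $\eps=\|u_0\|_2\le\eps_0$, the solution of \eqref{u}-\eqref{ic} is global, is bounded in $H^1$, and converges to a ground state. In addition
$$\int_\R\Big(\|r(t)\|_{H^1_{-\sigma}}^2+\|r(t)\|_{2+4/N}^{2N+4}\Big)dt<\infty .$$
\end{theorem}

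The next two theorems make no assumption on the sign of $g$.

\begin{theorem}\label{th:sig}
Let $N\ge4$ and $\alpha_1\ge\frac4{N+2}$, and assume (H1) and (H3). There is $\eps_0>0$ such that, if $\eps=\|u_0\|_\Sigma\le\eps_0$, the solution is global and
\begin{equation}\label{rate}
\|r(t)\|_p\le C\eps\la t\ra^{-N(\frac12-\frac1p)}\qquad\text{for all }2\le p\le2^*,\ t\in\R .
\end{equation}
Moreover there are $c_\pm\in\C$ and $r_\pm\in\Sigma$ such that
$$\lim_{t\to\pm\infty}\big\|u(t)-e^{-itE(|c_\pm|)}\Psi(c_\pm)-e^{it\Delta}r_\pm\big\|_{H^1}=0 .$$
\end{theorem}

\begin{theorem}\label{th:lp}
Let $N\ge3$ and $\alpha_1>\alpha_0(N)$, and assume (H1). Put $p_j=2+\alpha_j$ and $d_j=N(\frac12-\frac1{p_j})$. There is $\eps_0>0$ such that, if $\eps=\|u_0\|_{H^1}+\|u_0\|_{p_2'}\le\eps_0$, the solution is global and converges to a ground state, $e^{-it\Delta}r(t)$ has limits in $L^2$ as $t\to\pm\infty$, and
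$$\|r(t)\|_2\le C\eps,\qquad\|r(t)\|_{p_1}\le C\eps\la t\ra^{-d_1},\qquad\|r(t)\|_{p_2}\le C\eps\,\kappa(t).$$
Here $\kappa(t)=\la t\ra^{-\min\{d_2,\,N\alpha_1/2-1\}}$, multiplied by $\log(2+|t|)$ if $d_2=N\alpha_1/2-1$.
\end{theorem}

The rates in Theorem \ref{th:lp} are those of \cite[Theorem 3.1]{km45}, and for $N=3$ convergence to a ground state is in \cite{km3}. Both papers assume two derivatives of $g$ and integrability of the Fourier transforms of $g'(\Psi)$ and $g(\Psi)/\Psi$. We need neither assumption.

The obstruction to lower exponents comes from wide solitons of small amplitude. For $V=0$ this is classical, see \cite{cw}. We show that these solitons survive the potential.

\begin{proposition}\label{pr:sharp}
Let $V$ be even and satisfy (H1), and let $g(u)=-|u|^\alpha u$ with $0<\alpha<4/N$. For all small $\lambda>0$, equation \eqref{u} has a solution $e^{i\lambda^2t}\phi_\lambda$ whose distance to $\cM$ in $L^2_{-\sigma}$ is a positive constant. As $\lambda\to0$, $\phi_\lambda$ tends to zero in $H^1$. It also tends to zero in $L^{(2+\alpha)'}$ if $\alpha<\alpha_0(N)$, and in $\Sigma$ if $\alpha<4/(N+2)$.
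\end{proposition}

We begin with the facts common to the three theorems. It suffices to consider $t\ge0$, because $\overline{u(-t)}$ also solves \eqref{u}. We use the standard local theory \cite[Chapters 4--6]{caz}. The problem is locally well posed in $H^1$, the mass and the energy $\frac12\la u,Hu\ra+\int G(|u|)$ are conserved, and $H^2$ regularity persists. If $\nabla V$ is bounded and $u_0\in\Sigma$, then $u,\nabla u,xu$ are continuous in $L^2$ and have finite Strichartz norms on bounded intervals. In Theorem \ref{th:def} we have $G\ge0$, so $u$ is global and $\|u(t)\|_{H^1}$ is bounded in terms of mass and energy. In the other two theorems the conservation laws give a global solution with $\|u(t)\|_{H^1}\le C\eps$.

Write $\psi=\Psi(a(t))$ and
$$\cN=g(\psi+r)-g(\psi),\qquad W=\cN-g(r),\qquad n=\la\psi_0,\cN\ra .$$
Projecting \eqref{u} and \eqref{ev} onto $\psi_0$ gives
\begin{equation}\label{a}
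i\dot a=E(|a|)a+n .
\end{equation}
Since $D\Psi(a)[ia]=i\Psi(a)$, it follows that $i\partial_t\psi=E\psi+n\Phi$, where $\Phi=in^{-1}D\Psi(a)[-in]$ if $n\ne0$, and $\Phi=\psi_0$ if $n=0$. Note that $\la\psi_0,\Phi\ra=1$. Setting $\Pi f=f-\la\psi_0,f\ra\Phi$, we obtain two forms of the equation for $r$:
\begin{equation}\label{r}
i\partial_tr=Hr+\Pi\cN=-\Delta r+g(r)+F,\qquad F=Vr+W-n\Phi .
\end{equation}
By Proposition \ref{pr:cm},
\begin{equation}\label{basic}
|\nabla\psi|\le C|\psi|,\quad|\psi|\le C\eps e^{-\gamma|x|}\le\tfrac12,\quad|\Phi|+|\nabla\Phi|\le Ce^{-\gamma|x|},\quad\|r\|_2\le C\eps .
\end{equation}
In particular $\Pi$ is bounded on every $L^p$, uniformly in $t$. From \eqref{gest} we have $|W|\le C\min(|\psi|,|r|)\sum_j\max(|\psi|,|r|)^{\alpha_j}$. Hence
\begin{equation}\label{Wb}
\begin{aligned}
|W|&\le C|\psi|^\beta|r|,&|\cN|&\le C(|\psi|^\beta+|r|^\beta)|r|&&\text{where }|r|\le2,\\
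|W|&\le C|\psi||r|^{\alpha_2},&|\cN|&\le C|r|^{1+\alpha_2}&&\text{where }|r|>1 .
\end{aligned}
\end{equation}
We measure $r$ near the origin by
$$\ell(t)=\|r(t)\|_{L^2_{-\sigma}}\le C\eps,\qquad b(t)=\int_{|r|>1}\la x\ra^{-2\sigma}|r|^{1+\alpha_2}dx .$$
Then \eqref{basic} and \eqref{Wb} give
\begin{equation}\label{nb}
|n|\le C(\ell+b),\qquad\int|\Im(\bar rF)|\,dx\le C(\ell^2+b).
\end{equation}
The selection of a single ground state follows from conservation of mass, as in \cite{cm}.

\begin{lemma}\label{lm:sel}
Suppose that $u$ is bounded in $H^1$, that $\ell^2+b\in L^1(0,\infty)$, and that $\|r(t)\|_p\to0$ for one $p\in(2,2^*)$. Then $u$ converges to a ground state as $t\to+\infty$. The hypothesis on $\ell^2+b$ holds if $r\in L^2L^{2^*}$.
\end{lemma}

\noindent\textbf{Proof:} By interpolation $r(t)\to0$ in every $L^p$ with $2<p<2^*$. Hence $\ell$, $b$ and $n$ tend to zero. By \eqref{nb}, $\frac d{dt}\|r\|_2^2=2\int\Im(\bar rF)$ is integrable. So the right side of
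\begin{equation}\label{mass}
\|\Psi(|a(t)|)\|_2^2=\|u_0\|_2^2-\|r(t)\|_2^2-2\Re\la\psi,r\ra
\end{equation}
converges, and by Proposition \ref{pr:cm} $|a(t)|$ has a limit $a_+$. If $a_+=0$ we are done. Otherwise \eqref{a} gives $\frac d{dt}\arg a=-E(|a|)-\Re(n/a)\to-E(a_+)$, so $\arg a=-t(E(a_+)+\theta(t))$ with $\theta(t)\to0$. The last assertion follows from $\ell^2+b\le C(\|r\|_{2^*}^2+\|r\|_{2^*}^{2^*})$. $\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{th:def}.} Let $A\ge3$ be a parameter, $\omega=\la x/A\ra^{-1}$, and
$$D(t)=\int\big(\omega^3|\nabla r|^2+A^{-2}\omega^7|r|^2+\omega K(|r|)\big)dx,\qquad\Lambda=1+\sup_t\|r(t)\|_{H^1}.$$
Constants $C$ are independent of $A$ and $\Lambda$. Constants $C_A$ may depend on $A$ but not on $\Lambda$. Until the end of the third step we assume $u_0\in H^2$. Then $r\in C(\R,H^2)\cap C^1(\R,L^2)$, which justifies the computations.

The Sobolev inequality on the ball of radius $A$, and $2\sigma\ge7$, give
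\begin{equation}\label{D1}
\|r\|_{L^{2^*}(|x|<A)}^2\le CD,\qquad\int_{|x|>A}\la x\ra^{-2\sigma}|r|^2dx\le CA^{-5}D .
\end{equation}
By (H2) and H\"older's inequality, $b\le C\|r\|_2^{4/N}\|\la x\ra^{-\sigma}r\|_{2^*}^2+C\int\omega K(|r|)$. Since $\omega\ge\la x\ra^{-1}$, we conclude that
\begin{equation}\label{D2}
\|\la x\ra^{-3/2}\nabla r\|_2^2+\|r\|_{H^1_{-\sigma}}^2+b\le CD .
\end{equation}

\medskip
\noindent$\bullet$ \textbf{Virial estimate.} Let $\varrho=|r|^2$ and $\bj=\Im(\bar r\nabla r)$. From \eqref{r},
\begin{equation}\label{cont}
\partial_t\varrho=-2\nabla\cdot\bj+2\Im(\bar rF).
\end{equation}
For a smooth real function $\varphi$ with bounded derivatives of orders one to four, \eqref{r} also gives
\begin{equation}\label{vir}
\frac d{dt}\int\nabla\varphi\cdot\bj\,dx=\int\Big(2\nabla^2\varphi(\nabla r,\nabla\bar r)-\tfrac12\varrho\,\Delta^2\varphi+K(|r|)\Delta\varphi\Big)dx+\cE[\varphi],
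\end{equation}
where $\cE[\varphi]=\Re\int\bar F\,(2\nabla\varphi\cdot\nabla r+r\Delta\varphi)\,dx$. We claim that
\begin{equation}\label{err}
|\cE[\varphi]|\le C\ell D^{1/2}+C\eps^\beta D\qquad\text{if }|\nabla\varphi|\le\la x\ra\text{ and }|\Delta\varphi|\le N .
\end{equation}

The term $Vr$ in $F$ contributes at most $C\ell D^{1/2}$, by \eqref{D2} and $|V|\le C\la x\ra^{-2\sigma}$. After an integration by parts, the term $n\Phi$ contributes at most $C|n|\ell\le C\ell^2+C\eps b$. For the term $W$, fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and let $\Theta=\zeta(|r|)[G(|\psi+r|)-G(|r|)]$. Then
$$\nabla\Theta=\zeta\Re\big[\overline{(W+g(\psi))}\,\nabla r+\overline{g(\psi+r)}\,\nabla\psi\big]+\zeta'\,[G(|\psi+r|)-G(|r|)]\,\nabla|r| .$$
Therefore \eqref{basic} and \eqref{Wb} give
$$|\Re(\overline W\nabla r)-\nabla\Theta|+|\Theta|+|W||r|\le C|\psi|^\beta|r|(|r|+|\nabla r|)+C|\psi||r|^{1+\alpha_2}\one_{|r|>1}.$$
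As $\int\nabla\varphi\cdot\nabla\Theta=-\int\Theta\Delta\varphi$, the contribution of $W$ is at most $C\eps^\beta(\|r\|^2_{H^1_{-\sigma}}+b)$. With \eqref{D2} this proves \eqref{err}.

Now take $\varphi=A^2\la x/A\ra$. A direct computation gives
\begin{equation}\label{phi}
\begin{gathered}
\nabla\varphi=\omega x,\qquad\nabla^2\varphi\ge\omega^3I,\qquad\Delta\varphi=(N-1)\omega+\omega^3,\\
-A^2\Delta^2\varphi=(N-1)(N-3)\omega^3+6(N-3)\omega^5+15\omega^7 .
\end{gathered}
\end{equation}
So the integral on the right of \eqref{vir} is at least $D$. For small $\eps$, \eqref{err} shows that the whole right side is at least $D/2-C\ell^2$. Since $|\nabla\varphi|\le A$, we get for every $T>0$
\begin{equation}\label{step1}
\int_0^TD\,dt\le CA\eps\Lambda+C\int_0^T\ell^2dt .
\end{equation}

\medskip
\noindent$\bullet$ \textbf{Local estimate.} Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put $\chi(x)=\chi_0(\log|x|/\log A)$ and $\eta=(\log A)^{-1/3}$. The derivatives of $\chi$ are supported in $\sqrt A\le|x|\le A$, where $|x||\nabla\chi|+|x|^2|\Delta\chi|\le C/\log A$. Hence
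\begin{equation}\label{chi}
\|\nabla\chi\|_N+\|\Delta\chi\|_{N/2}\le C\eta .
\end{equation}
The function $z=\chi r$ solves $i\partial_tz=Hz+h_1+h_2$, where
$$h_1=2\nabla\chi\cdot\nabla r+r\Delta\chi+\chi\Pi(\cN\one_{|r|\le1}),\qquad h_2=\chi\Pi(\cN\one_{|r|>1}).$$
We have $\|\chi\Pi f\|_q\le C_A\|\la x\ra^{-2\sigma}f\|_q$ for all $q$. By H\"older's inequality and $\|r\|_2\le C\eps$, we also have $\|\la x\ra^{-\sigma}(|\psi|^\beta+|r|^\beta)\|_{N/2}\le C\eps^\beta$. Thus \eqref{Wb}, \eqref{D1}, \eqref{D2} and \eqref{chi} give
\begin{equation}\label{h12}
\|h_1\|_{2_*}\le(C\eta+C_A\eps^\beta)D^{1/2},\qquad\|h_2\|_1\le C_AD .
\end{equation}

To use the $L^1$ bound we regularize by $S=e^{-\tau H}$ with $\tau=A^{-4}$. The pointwise bound $|e^{-sH}f|\le e^{s\|V\|_\infty}e^{s\Delta}|f|$ shows that $S$ is bounded on each $L^p$ uniformly in $A$. It also shows that $e^{-\tau H/2}$ maps $L^1$ to $L^2$ and $L^2$ to $L^\infty$. Since $S$ commutes with $U(t)$, (H1)(iii) gives
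$$\|SU(t)\|_{L^1\to L^\infty}\le C_A\la t\ra^{-N/2}.$$
By Duhamel's formula $SP_cz=y_1+y_2$, where
$$y_1=S\Big(U(t)z(0)-i\int_0^tU(t-s)h_1\,ds\Big),\qquad y_2=-i\int_0^tSU(t-s)h_2\,ds .$$
The endpoint Strichartz estimate \eqref{str}, Young's inequality and \eqref{h12} yield
\begin{equation}\label{y12}
\begin{gathered}
\int_0^T\|y_1\|_{2^*}^2dt\le C\eps^2+(C\eta^2+C_A\eps^\beta)\int_0^TD\,dt,\\
\int_0^T\|y_2\|_\infty dt\le C_A\int_0^TD\,dt .
\end{gathered}
\end{equation}

Next we compare $r$ with $SP_cz$. Since $r-z$ vanishes for $|x|<\sqrt A$, \eqref{D1} and H\"older's inequality give $\|r-z\|_{L^2_{-\sigma}}\le C\eta D^{1/2}$. The same bound holds for $\|z-P_cz\|_2=|\la\psi_0,z-r\ra|$. By the spectral theorem,
$$\|(1-S)P_cz\|_2\le C\tau^{1/2}\|z\|_{H^1}\le C\tau^{1/2}AD^{1/2}\le C\eta D^{1/2}.$$
Hence $\ell\le\ell_1+\ell_2$, with $\ell_1=C\eta D^{1/2}+C\|y_1\|_{2^*}$ and $\ell_2=C\|y_2\|_\infty$. It follows that $\ell^2\le\ell_1^2+2\ell\ell_2\le\ell_1^2+C\eps\ell_2$. By \eqref{y12},
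$$\int_0^T\ell^2dt\le C\eps^2+(C\eta^2+C_A\eps^\beta)\int_0^TD\,dt .$$
We insert this in \eqref{step1}, where $\int_0^TD\,dt$ is finite. We choose first $A$ large and then $\eps_0$ small, both independently of $\Lambda$. From now on $A$ is fixed, and we obtain
\begin{equation}\label{Dint}
\int_0^\infty D\,dt\le C\Lambda .
\end{equation}

\medskip
\noindent$\bullet$ \textbf{Interaction Morawetz estimate.} Let $\varphi=\la x\ra$ and
$$I(t)=\iint\varrho(y)\,\nabla\varphi(x-y)\cdot\bj(x)\,dx\,dy,\qquad\text{so that }|I|\le C\Lambda .$$
We differentiate $I$ using \eqref{cont}, and \eqref{vir} with the weights $\varphi(\cdot-y)$. The terms containing the matrix $M=\nabla^2\varphi(x-y)\ge0$ add up to
$$2\iint\big[\varrho(y)|M^{1/2}\nabla r(x)|^2-M\bj(x)\cdot\bj(y)\big]dx\,dy .$$
This is nonnegative, because $M$ is symmetric under $x\leftrightarrow y$ and
$$2|M\bj(x)\cdot\bj(y)|\le\varrho(y)|M^{1/2}\nabla r(x)|^2+\varrho(x)|M^{1/2}\nabla r(y)|^2 .$$
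The term containing $K$ is also nonnegative. The terms containing $F$ are at most $C\Lambda D$ in absolute value, by \eqref{err}, which is uniform in $y$, and by \eqref{nb} and \eqref{D2}. Finally $-\Delta^2\varphi\ge15\la x\ra^{-7}$, by the computation \eqref{phi} with $A$ replaced by $1$. Integrating in time and using \eqref{Dint}, we get
$$\int_0^\infty\!\!\iint\frac{\varrho(t,x)\varrho(t,y)}{\la x-y\ra^7}\,dx\,dy\,dt\le C\Lambda^2 .$$
Fix $0\le\xi\in C_c^\infty$ equal to $1$ on the unit cube, and let $\mu(t)=\sup_y\int\xi(x-y)\varrho(t,x)\,dx$. Then
\begin{equation}\label{muint}
\int_0^\infty\mu^2dt\le C\Lambda^2 .
\end{equation}

\medskip
\noindent$\bullet$ \textbf{Conclusion.} For general $u_0\in H^1$ we mollify the data. Continuous dependence in $H^1$ and Fatou's lemma show that the integrals in \eqref{Dint} and \eqref{muint} are still finite. By \eqref{cont}, \eqref{nb} and the $H^1$ bound, $\mu$ is Lipschitz on $[0,\infty)$. Hence $\mu(t)\to0$. Summing the H\"older and Sobolev inequalities over unit cubes gives
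$$\|r\|_{2+4/N}^{2+4/N}\le C\mu^{2/N}\|r\|_{H^1}^2 .$$
So $\|r(t)\|_{2+4/N}$ tends to zero and belongs to $L^{2N+4}(0,\infty)$. The theorem now follows from \eqref{D2} and Lemma \ref{lm:sel}. $\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{th:sig}.} Let
\begin{equation}\label{J}
J=x+2it\nabla=e^{it\Delta}xe^{-it\Delta}=2it\,e^{i|x|^2/4t}\,\nabla\,e^{-i|x|^2/4t},
\end{equation}
and let $\Gamma$ range over $1,\nabla,J$. These operators commute with $i\partial_t+\Delta$. For $j=1,2$ define $m_j\in(2,2^*)$ by $1-2/m_j=\alpha_j/2^*$. The corresponding Strichartz time exponent $q_j$ satisfies $2/q_j=(N-2)\alpha_j/4$. The hypothesis $\alpha_j\ge4/(N+2)$ means exactly that
\begin{equation}\label{scal}
1-2/q_j\le\alpha_j .
\end{equation}
We use the dyadic intervals $I_k$ and the norms $S_m,S_m'$ defined in Section \ref{se:lin}. With all time norms taken on $[0,T]$, put
$$\cX=\sum_\Gamma\|\Gamma r\|_{L^\infty L^2\cap L^2L^{2^*}\cap S_{m_1}\cap S_{m_2}},\qquad\cY=\|\la t\ra r\|_{L^2H^1_{-\sigma}} .$$
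These are finite and continuous in $T$, and at most $C\eps$ at $T=0$. We write $\cX[v],\cY[v]$ for the same norms of another function $v$. By \eqref{J} and Sobolev's inequality,
\begin{equation}\label{dec}
\|r(t)\|_{2^*}\le C\la t\ra^{-1}\cX .
\end{equation}
Split $r=v+y$, where
$$i\partial_tv+\Delta v=g(r),\quad v(0)=r(0),\qquad i\partial_ty+\Delta y=F,\quad y(0)=0 .$$

\noindent$\bullet$ \textbf{Estimate of $v$.} With $\zeta$ as in the previous proof, let $g_2(z)=\zeta(|z|)g(z)$ and $g_1=g-g_2$. Gauge invariance and \eqref{J} give $|\Gamma g_j(r)|\le C|r|^{\alpha_j}|\Gamma r|$. By H\"older's inequality and \eqref{dec},
$$\|\Gamma g_j(r)\|_{L^{q_j'}(I_k,L^{m_j'})}\le C2^{k(1-2/q_j-\alpha_j)}\cX^{\alpha_j}\|\Gamma r\|_{L^{q_j}(I_k,L^{m_j})}.$$
By \eqref{scal} it follows that $\|\Gamma g_j(r)\|_{S_{m_j}'}\le C\cX^{1+\alpha_j}$. Theorem \ref{th:free} then gives
\begin{equation}\label{v}
\cX[v]+\cY[v]\le C\lambda,\qquad\lambda=\eps+\cX^{1+\alpha_1}+\cX^{1+\alpha_2}.
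\end{equation}

\noindent$\bullet$ \textbf{The localized terms.} By (H3), for all $z,w\in\C$ not both zero,
$$|Dg(z+w)-Dg(z)|\le C|w|\sum_j(|z|+|w|)^{\alpha_j-1}.$$
Indeed, this is the mean value theorem if $|w|\le|z|/2$, and it follows from \eqref{gest} otherwise. We apply it to
$$\nabla W=[Dg(\psi+r)-Dg(r)]\nabla r+[Dg(\psi+r)-Dg(\psi)]\nabla\psi .$$
We use $|\nabla\psi|\le C|\psi|$, and $\alpha_2-1\le2/(N-2)$, which holds for $N\ge4$. The result is
$$|W|+|\nabla W|\le C|\psi|^\beta\big(1+|r|^{2/(N-2)}\big)(|r|+|\nabla r|).$$
Here $|r|^{2/(N-2)}$ is bounded in $L^N$. Also $|\la\psi_0,g(r)\ra|\le C\eps^\beta\|\la x\ra^{-\sigma}r\|_{2^*}$. Hence
\begin{equation}\label{nu}
\|W\|_{H^1_\sigma}+|n|\le C\eps^\beta\nu,\qquad\text{where }\nu(t)=\|r\|_{H^1_{-\sigma}}+\|\la x\ra^{-1}\nabla r\|_{2^*}.
\end{equation}
Since $2it\nabla r=Jr-xr$, we have $\|\la t\ra\nu\|_{L^2(0,T)}\le C(\cX+\cY)$.

\medskip
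\noindent$\bullet$ \textbf{Estimate of $y$.} We have $i\partial_ty=Hy+Vv+W-n\Phi$ and $\la\psi_0,y\ra=-\la\psi_0,v\ra$. Multiplication by $V$ maps $H^1_{-\sigma}$ to $H^1_\sigma$. So Lemma \ref{lm:loc}, \eqref{v} and \eqref{nu} give
$$\cY\le\cY[v]+\cY[y]\le C\lambda+C\eps^\beta(\cX+\cY).$$
Moreover $\|\Gamma F\|_{2_*}\le C\la t\ra\|F\|_{H^1_\sigma}$. Theorem \ref{th:free}(i) with $\tilde m=2^*$ therefore gives
$$\cX[y]\le C\|\la t\ra F\|_{L^2H^1_\sigma}\le C\cY+C\eps^\beta(\cX+\cY).$$
Altogether $\cX+\cY\le C\lambda+C\eps^\beta(\cX+\cY)$. By continuity in $T$, we get $\cX+\cY\le C\eps$ on $[0,\infty)$ if $\eps$ is small.

\medskip
\noindent$\bullet$ \textbf{Asymptotics.} Estimate \eqref{rate} follows from \eqref{dec} by interpolation with $L^2$. By Theorem \ref{th:free}(i), each $e^{-it\Delta}\Gamma r$ converges in $L^2$. That is, $e^{-it\Delta}r(t)$ has a limit $r_+$ in $\Sigma$.

By Lemma \ref{lm:sel}, $|a(t)|\to a_+$. If $a_+=0$ we take $c_+=0$, so suppose $a_+>0$. Since $\la t\ra\nu\in L^2$, the functions $\ell$ and $n$ are integrable. Since $|\frac d{dt}\|r\|_2^2|\le C\nu^2$, the function $\|r(t)\|_2^2$ is within $C\la t\ra^{-2}$ of its limit. The derivative of $\|\Psi(a)\|_2^2$ at $a_+$ is positive by the proof of Proposition \ref{pr:cm}, and $E$ is $C^1$ near $a_+$. So \eqref{mass} shows that $E(|a(t)|)-E(a_+)$ is integrable. By \eqref{a}, the function $e^{itE(a_+)}a(t)$ has an integrable derivative. Its limit is the required $c_+$. $\Box$

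\bigskip
\noindent\textbf{Proof of Theorem \ref{th:lp}.} Write $\cN=wr+f_1+f_2$, where the three terms are the restrictions of $\cN$ to $\{0<|r|\le|\psi|\}$, $\{|\psi|<|r|\le1\}$ and $\{|r|>1\}$. Then $|w|\le C|\psi|^\beta$ and $|f_j|\le C|r|^{1+\alpha_j}$. The linear operators $B(t)z=\Pi(wz)$ map $L^2+L^\infty$ to $L^1\cap L^2$ with norm at most $C\eps^\beta$, and
\begin{equation}\label{rB}
i\partial_tr=Hr+Br+\Pi(f_1+f_2).
\end{equation}
We iterate Duhamel's formula in the term $Br$. The series converges in $L^2$ on bounded time intervals. With the propagator $\Omega$ of Theorem \ref{th:om}, we obtain $r=r_1+r_2$, where
$$r_1=\Omega(t,0)r(0)-i\int_0^t\Omega(t,s)\Pi f_1\,ds,\qquad r_2=-i\int_0^t\Omega(t,s)\Pi f_2\,ds .$$

The condition $\alpha_1>\alpha_0(N)$ is equivalent to $(1+\alpha_1)d_1>1$. It implies $\alpha_1>2/N$, and also $N\alpha_1/2-1=(2+\alpha_1)d_1-1>d_1$. In particular $\kappa(t)\le C\la t\ra^{-d_1}$. Let
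$$M=\eps+\sup_{0\le t\le T}\la t\ra^{d_1}\big(\|r(t)\|_{p_1}+\|r(t)\|_{p_2}\big),\qquad\lambda=\eps+M^{1+\alpha_1},$$
and suppose $M\le1$. For $t\le1$ all the claimed bounds follow from $\|r\|_{H^1}\le C\eps$, so let $1\le t\le T$.

We have $\|f_j(s)\|_{p_j'}\le C\lambda\la s\ra^{-(1+\alpha_1)d_1}$, and $d_j<1$. Theorem \ref{th:om} gives
$$\|r_j(t)\|_{p_j}\le C\lambda t^{-d_j},\qquad j=1,2 .$$
Pointwise, $|r|\le2|r_1|+\min(|r|,2|r_2|)$. The minimum has $L^2$ norm at most $C\eps$ and $L^{p_2}$ norm at most $C\lambda t^{-d_2}$. H\"older's inequality then gives $\|r(t)\|_{p_1}\le C\lambda t^{-d_1}$.

The exponent $q=(1+\alpha_1)p_2'$ lies in $[2,p_1]$, because $\alpha_1>2/N$ and $2_*<p_2'\le p_1'$. Hence $\|f_1(s)\|_{p_2'}\le C\|r(s)\|_q^{1+\alpha_1}\le C\lambda\la s\ra^{d_2-N\alpha_1/2}$, and
$$\|r_1(t)\|_{p_2}\le C\eps t^{-d_2}+C\lambda\int_0^t(t-s)^{-d_2}\la s\ra^{d_2-N\alpha_1/2}ds\le C\lambda\kappa(t).$$
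Thus $M\le C(\eps+M^{1+\alpha_1})$. By continuity in $T$ we get $\lambda\le C\eps$ for all $T$, which proves the decay estimates.

Finally, $\|f_j(t)\|_{p_j'}$ is bounded and integrable, so $f_j$ lies in a dual Strichartz space. Since $\|Br\|_{2_*}\le C\eps^\beta\|r\|_{2^*}$, estimate \eqref{str} applied to \eqref{rB} on $[0,T]$ bounds $\|r\|_{L^2([0,T],L^{2^*})}$ uniformly in $T$. So Lemma \ref{lm:sel} applies. Also $(i\partial_t+\Delta)r=Vr+Br+\Pi(f_1+f_2)$ is a sum of functions in dual Strichartz spaces. Hence $e^{-it\Delta}r(t)$ converges in $L^2$. $\Box$

\bigskip
\noindent\textbf{Proof of Proposition \ref{pr:sharp}.} Let $p=2+\alpha$, $V_\lambda=\lambda^{-2}V(\cdot/\lambda)$, $R_\lambda=(-\Delta+V_\lambda+1)^{-1}$ and $R=(-\Delta+1)^{-1}$. The function $\phi_\lambda(x)=\lambda^{2/\alpha}Q_\lambda(\lambda x)$ solves \eqref{ev} with $E=-\lambda^2$ if
\begin{equation}\label{Q}
Q_\lambda=R_\lambda(|Q_\lambda|^\alpha Q_\lambda).
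\end{equation}

We first show that $R_\lambda\to R$ in the operator norm from $L^{p'}$ to $L^p$. For $f\in L^2\cap L^{2_*}$, apply the endpoint case of \eqref{str} on $[0,T]$ to $z=e^{i\lambda^2t}(H+\lambda^2)^{-1}P_cf$, which solves $i\partial_tz=Hz-e^{i\lambda^2t}P_cf$. Letting $T\to\infty$ gives $\|(H+\lambda^2)^{-1}P_cf\|_{2^*}\le C\|f\|_{2_*}$. The component along $\psi_0$ obeys the same bound for small $\lambda$. By scaling, $R_\lambda:L^{2_*}\to L^{2^*}$ is uniformly bounded. As $\|V_\lambda\|_{N/2}=\|V\|_{N/2}$, so is $R_\lambda=(1-R_\lambda V_\lambda)R:L^{p'}\to L^{2^*}$. Take $m$ slightly less than $N/2$ and put $1/q=1/m+1/2^*$. Then $R$ maps $L^q$ to $L^p$, because $p<2^*$, and $\|V_\lambda\|_m\to0$. Hence $R_\lambda-R=-RV_\lambda R_\lambda\to0$.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^{1+\alpha}$. The kernel of $-\Delta+1-(1+\alpha)Q^\alpha$ is spanned by the odd functions $\partial_kQ$, see \cite{kw,cgnt}. Since $RQ^\alpha$ is compact, $1-(1+\alpha)RQ^\alpha$ is invertible on the even real functions in $L^p$. The implicit function theorem gives even solutions of \eqref{Q} with $Q_\lambda\to Q$ in $L^p$. They are bounded in $L^{2^*}$ by \eqref{Q}, and then in $H^1$ because $Q_\lambda=R(|Q_\lambda|^\alpha Q_\lambda-V_\lambda Q_\lambda)$.

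Testing the equation with $w^2Q_\lambda$, where $w=\min(e^{|x|/2},k)$, gives
$$\|\nabla(wQ_\lambda)\|_2^2+\tfrac34\|wQ_\lambda\|_2^2\le\int(|Q_\lambda|^\alpha+|V_\lambda|)\,|wQ_\lambda|^2dx .$$
Outside a large fixed ball, $|Q_\lambda|^\alpha$ is small in $L^{p/\alpha}$ and $V_\lambda$ is small in $L^{N/2}$, uniformly for small $\lambda$. That part of the integral is absorbed on the left, and the rest is bounded. Letting $k\to\infty$ we get $\|e^{|x|/2}Q_\lambda\|_{H^1}\le C$. Therefore
$$\|\phi_\lambda\|_{H^1}\le C\lambda^{\frac2\alpha-\frac N2},\qquad\|\phi_\lambda\|_{p'}\le C\lambda^{\frac2\alpha-\frac N{p'}},\qquad\|\phi_\lambda\|_\Sigma\le C\lambda^{\frac2\alpha-\frac N2-1}.$$
The three exponents are positive for $\alpha<4/N$, $\alpha<\alpha_0(N)$ and $\alpha<4/(N+2)$ respectively. Finally $\phi_\lambda\ne0$ and $-\lambda^2>E_0/2$, so $\phi_\lambda\notin\cM$. Since $\cM$ is compact and invariant under phase rotations, the distance from $e^{i\lambda^2t}\phi_\lambda$ to $\cM$ is a positive constant. $\Box$

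\section{Linear Estimates}\label{se:lin}
For $m\ge2$ define $q(m)$ by $2/q(m)=N(\frac12-\frac1m)$. By (H1)(iii) and the theorem of Keel and Tao \cite{kt}, for all $m,\tilde m\in[2,2^*]$,
\begin{equation}\label{str}
\Big\|U(t)z_0-i\int_0^tU(t-s)f(s)\,ds\Big\|_{L^{q(m)}L^m}\le C\|z_0\|_2+C\|f\|_{L^{q(\tilde m)'}L^{\tilde m'}}.
\end{equation}
The same holds with $e^{it\Delta}$ in place of $U(t)$. All the estimates of this section apply on $[0,T]$ after truncating $f$. We start with a time weighted local decay estimate.

\begin{lemma}\label{lm:loc}
If $N\ge4$, then $\big\|\la t\ra\int_0^tU(t-s)f(s)\,ds\big\|_{L^2H^1_{-\sigma}}\le C\|\la t\ra f\|_{L^2H^1_\sigma}$.
\end{lemma}

\noindent\textbf{Proof:} Since $\sigma>N/2$, unitarity and (H1)(iii) give $\|U(t)\|_{H^k_\sigma\to H^k_{-\sigma}}\le C\la t\ra^{-N/2}$ for $k=0$. The case $k=2$ follows because $U$ commutes with $H$ and $\|h\|_{H^2_s}$ is equivalent to $\|h\|_{L^2_s}+\|Hh\|_{L^2_s}$. The case $k=1$ follows by interpolation. Let $\nu(s)=\|f(s)\|_{H^1_\sigma}$. By $\la t\ra\le\la s\ra+|t-s|$ and Young's inequality, the left side is at most
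$$C\|\la t\ra^{-N/2}\|_{L^1}\|\la t\ra\nu\|_{L^2}+C\|\la t\ra^{1-N/2}\|_{L^2}\|\nu\|_{L^1}\le C\|\la t\ra\nu\|_{L^2}.\qquad\Box$$

\medskip
Let $I_0=[0,1]$ and $I_k=[2^{k-1},2^k]$ for $k\ge1$. For $2<m\le2^*$ put
$$\|z\|_{S_m}^2=\sum_k\|z\|^2_{L^{q(m)}(I_k,L^m)},\qquad\|f\|_{S_m'}^2=\sum_k\|f\|^2_{L^{q(m)'}(I_k,L^{m'})}.$$
For $m=2^*$ these are the norms of $L^2L^{2^*}$ and $L^2L^{2_*}$. They play the role of the Lorentz norms in \cite{no}. As before, $\Gamma$ ranges over $1,\nabla,J$.

\begin{theorem}\label{th:free}
Let $i\partial_tz+\Delta z=f$, $z(0)=z_0$, and $m,\tilde m\in(2,2^*]$.
\begin{itemize}
\item[(i)] $\|z\|_{L^\infty L^2}+\|z\|_{S_m}\le C\|z_0\|_2+C\|f\|_{S_{\tilde m}'}$. If the right side is finite, $e^{-it\Delta}z(t)$ converges in $L^2$ as $t\to\infty$.
\item[(ii)] If $N\ge4$ and $\tilde m<2^*$, then $\|\la t\ra z\|_{L^2H^1_{-\sigma}}\le C\|z_0\|_\Sigma+C\sum_\Gamma\|\Gamma f\|_{S_{\tilde m}'}$.
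\end{itemize}
\end{theorem}

\noindent\textbf{Proof:} $(i)$ Let $T_jf(t)=\int_{I_j}e^{i(t-s)\Delta}f(s)\,ds$, and write $[f]_j$ for the norm of $f$ in $L^{q(\tilde m)'}(I_j,L^{\tilde m'})$. Suppose that $k\ge j+2$, that $\vartheta>0$, and that $(1-\vartheta)\mu$ and $(1-\vartheta)\tilde m$ lie in $[2,2^*]$. We claim that
\begin{equation}\label{off}
\|T_jf\|_{L^{q(\mu)}(I_k,L^\mu)}\le C2^{-(k-j)\vartheta N/4}[f]_j .
\end{equation}
We interpolate as in Foschi \cite{fo}. As an operator from functions on $I_j$ to functions on $I_k$, $T_j$ satisfies the Strichartz estimate with space exponents $(1-\vartheta)\mu$ and $(1-\vartheta)\tilde m$. It also maps $L^1L^1$ to $L^\infty L^\infty$ with norm at most $C2^{-kN/2}$. Interpolation with parameter $\vartheta$ gives
$$\|T_jf\|_{L^{q_1}(I_k,L^\mu)}\le C2^{-k\vartheta N/2}\|f\|_{L^{q_2}(I_j,L^{\tilde m'})},\quad\frac1{q_1}=\frac1{q(\mu)}-\frac{\vartheta N}4,\quad\frac1{q_2}=\frac1{q(\tilde m)'}+\frac{\vartheta N}4 .$$
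H\"older's inequality in time costs a factor $2^{(k+j)\vartheta N/4}$, and \eqref{off} follows.

We use \eqref{off} with $\mu=m$ and small $\vartheta$ when $k\ge j+2$, and \eqref{str} when $|k-j|\le1$. Young's inequality for sequences then bounds the Duhamel integral from $S_{\tilde m}'$ to $S_m$. In the same way, by symmetry in $j$ and $k$,
$$\Big\|\int_0^\infty e^{-is\Delta}f\,ds\Big\|_2^2=\sum_{j,k}\int_{I_k}\la f,T_jf\ra\,dt\le C\|f\|_{S_{\tilde m}'}^2 .$$
This gives the estimate for $e^{it\Delta}z_0$ by duality. Applied to restrictions of $f$ to time intervals, it gives the $L^\infty L^2$ bound and the convergence.

$(ii)$ Since $2it\nabla z=Jz-xz$ and $\la x\ra^{-2}\in L^N$, we have
\begin{equation}\label{grad}
\la t\ra\|\la x\ra^{-3}\nabla z\|_2\le C\sum_\Gamma\|\Gamma z\|_{2^*},
\end{equation}
and (i) controls the right side in $L^2(0,\infty)$. It remains to estimate $t\|z\|_{L^2_{-\sigma}}$. If $N\ge5$, \eqref{J} and Sobolev's inequality give $t\|z\|_{2N/(N-4)}\le C\|Jz\|_{2^*}$, which suffices.

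Let $N=4$, so that $\sigma=2^*=4$. Fix a real $\phi\in C_c^\infty(\{|x|<1\})$ with $\int\phi=1$. Poincar\'e's inequality in the unit ball and Hardy's inequality along rays give
$$\|\la x\ra^{-4}z\|_2\le C|\la\phi,z\ra|+C\|\la x\ra^{-3}\nabla z\|_2 .$$
By \eqref{grad} it is enough to bound $t\la\phi,z\ra$ in $L^2(0,\infty)$.

For a Schwartz function $h$, let $A(\rho)$ be the mean of $\overline{\hat\phi}\,\hat h$ over the sphere $|\xi|=\rho$. Then $\la\phi,e^{it\Delta}h\ra=c\int_0^\infty e^{-it\lambda}\lambda A(\sqrt\lambda)\,d\lambda$. We integrate by parts, and use Plancherel's theorem in $t$ and Hardy's inequality in $\R^4$. This gives
\begin{equation}\label{trace}
\|t\la\phi,e^{it\Delta}h\ra\|_{L^2(\R)}^2\le C\int_0^\infty\big(|A|^2\rho+|A'|^2\rho^3\big)d\rho\le C\|\nabla\hat h\|_2^2\le C\|xh\|_2^2 .
\end{equation}
By density this settles the contribution of $z_0$.

By \eqref{trace} and the dual Strichartz estimate, the operator on vector fields
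$$\mathbf f\mapsto t\int\Big\la\phi,\ e^{it\Delta}\Big(\frac x{|x|^2}\cdot e^{-is\Delta}\mathbf f(s)\Big)\Big\ra\,ds$$
is bounded from $L^{q(\tilde m)'}L^{\tilde m'}$ to $L^2(0,\infty)$. Since $q(\tilde m)'<2$, the Christ--Kiselev lemma \cite{ck} shows that it stays bounded when the integral is restricted to $s<t$. For $\mathbf f=Jf$ the integrand equals $\la\phi,e^{i(t-s)\Delta}f(s)\ra$, by \eqref{J}. So the part of $f$ on $I_j$, for $j=k-1$ or $j=k$, contributes at most $C[Jf]_j$ to $\|t\la\phi,z\ra\|_{L^2(I_k)}$.

For $j\le k-2$, fix a small $\vartheta$ and let $1/\mu_\pm=\frac14\mp\epsilon$, with $\epsilon>0$ so small that \eqref{off} applies to both $\mu_+$ and $\mu_-$. In $\R^4$ we have $|h|\le C|x|^{-3}*|\nabla h|$. Splitting the kernel at the optimal radius gives $\|h\|_\infty^2\le C\|\nabla h\|_{\mu_+}\|\nabla h\|_{\mu_-}$. By \eqref{J},
$$t\|T_jf\|_\infty\le C\|T_j(Jf)\|_{\mu_+}^{1/2}\|T_j(Jf)\|_{\mu_-}^{1/2}.$$
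As $1/q(\mu_+)+1/q(\mu_-)=1$, H\"older's inequality and \eqref{off} give
$$\|t\,T_jf\|_{L^2(I_k,L^\infty)}\le C2^{-(k-j)\vartheta}[Jf]_j .$$
Summing over $j$, and then in $\ell^2$ over $k$, completes the proof. $\Box$

\medskip
The last estimate replaces \cite[Theorems 4.1 and 4.2]{km45}. We need it only for $p<2^*$, where the singularity of $U(t)$ at $t=0$ is integrable. For this reason no smoothness of the perturbation is required.

\begin{theorem}\label{th:om}
Let $2<p<2^*$ and $d=N(\frac12-\frac1p)$. Let $B(t)$ be a strongly measurable family of linear operators from $Y=L^2+L^\infty$ to $X=L^1\cap L^2$, with norms at most $\eta$. For $t>s$ define $\Omega=\sum_{k\ge0}\Omega_k$, where $\Omega_0(t,s)=U(t-s)$ and
$$\Omega_k(t,s)=(-i)^k\!\!\int\limits_{s<\tau_1<\dots<\tau_k<t}\!\!U(t-\tau_k)B(\tau_k)U(\tau_k-\tau_{k-1})\cdots B(\tau_1)U(\tau_1-s)\,d\tau .$$
If $\eta$ is small enough, depending on $p$ and $V$, then $\|\Omega(t,s)\|_{L^{p'}\to L^p}\le C(t-s)^{-d}$.
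\end{theorem}

\noindent\textbf{Proof:} On $(0,\infty)$ let $e(t)=\la t\ra^{-N/2}$, $e_d(t)=t^{-d}$ and $e_0=e_d\one_{(0,1)}$. By (H1)(iii), unitarity and interpolation,
$$\|U(t)\|_{X\to Y}\le Ce(t),\qquad\|U(t)\|_{L^{p'}\to L^p}\le Ce_d(t).$$
Since $d<1<N/2$, we have $e*e\le Ce$, $e*e_d\le Ce_d$ and $e_0*e_d\le Ce_d$. For $k\ge1$ write $\Omega_k=\Omega_k'+\Omega_k''$, where $\Omega_k''$ is the part of the integral on which $t-\tau_k\ge1$ and $\tau_1-s\ge1$.

In $\Omega_k'$ at least one of these two gaps is less than $1$. We estimate the outer propagators from $L^{p'}$ to $L^p$ and the inner ones from $X$ to $Y$. As $L^p\subset Y$ and $X\subset L^{p'}$,
$$\|\Omega_k'(t,s)\|_{L^{p'}\to L^p}\le(C\eta)^k\,(e_0*e^{*(k-1)}*e_d)(t-s)\le(C\eta)^k(t-s)^{-d},$$
where $e^{*0}$ is the Dirac mass.

In $\Omega_k''$ both outer propagators map $L^1$ to $L^\infty$ with norm at most $Ce$. Hence
$$\|\Omega_k''(t,s)\|_{L^1\to L^\infty}\le(C\eta)^ke^{*(k+1)}(t-s)\le(C\eta)^k(t-s)^{-N/2}.$$
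For $h,v\in L^2$, Young's inequality and the endpoint case of \eqref{str}, with $L^{2^*}\subset Y$, give
$$|\la h,\Omega_k''(t,s)v\ra|\le(C\eta)^k\|U(\cdot)h\|_{L^2(\R,Y)}\|U(\cdot)v\|_{L^2(\R,Y)}\le(C\eta)^k\|h\|_2\|v\|_2 .$$
By the Riesz--Thorin theorem, $\|\Omega_k''(t,s)\|_{L^{p'}\to L^p}\le(C\eta)^k(t-s)^{-d}$. Summing over $k$ proves the theorem. $\Box$

\end{document}
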